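\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Bad}{\mathcal B}
\newcommand{\bC}{\mathbf C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\Ric}{Ric}
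\DeclareMathOperator{\tr}{tr}

\title[Stable free-boundary integral varifolds]{Optimal regularity and compactness for stable free-boundary integral varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the free-boundary version of Wickramasekera's regularity and compactness theory. Let $V$ be a free-boundary stationary integral $n$-varifold in an $(n+1)$-dimensional Riemannian manifold-with-boundary. Suppose that its regular part is stable and that it has no classical singularities. Then, outside a closed set of Hausdorff dimension at most $n-7$, $V$ is locally either a smooth embedded free-boundary minimal hypersurface or a sum of $C^{1,1}$ graphs touching the boundary. The class of such varifolds is compact under mass bounds.

We assume nothing on the size of the singular set or on the convexity of the boundary, and neither minimality nor stability is required on the touching set. If $V$ has no mean curvature there, the touching sheets and the convergence are smooth. In particular, the hypothesis of Bellettini, Li, Parise and Sarnataro that the singular set has locally finite $\Hc^{n-2}$-measure can be replaced, for free-boundary stationary varifolds, by the sharp hypothesis that it has zero $\Hc^{n-1}$-measure.
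\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M^{n+1},g)$, $n\ge2$, be a smooth Riemannian manifold-with-boundary. An integral $n$-varifold $V$ in $M$ is \emph{free-boundary stationary} if $\delta V(Y)=0$ for every compactly supported $C^1$ vector field $Y$ that is tangent to $\partial M$ along $\partial M$. This paper determines the regularity of such a varifold when its regular part is stable, with no a priori bound on its singular set.

When $\partial M=\emptyset$, the theory was built in two stages. Schoen and Simon \cite{SS} proved regularity and compactness for stable minimal hypersurfaces whose singular set has locally finite $\Hc^{n-2}$-measure. Wickramasekera \cite{Wic} then replaced this condition by a necessary one, the absence of classical singularities.

For free boundaries, the first stage was completed by Bellettini, Li, Parise and Sarnataro \cite[Theorem 1.1]{BLPS}, after earlier work in convex domains \cite{GJ,DR} and in low dimensions \cite{GLZ}. They ask for the second stage in \cite[Question 1.23]{BLPS}. Li, Parise and Sarnataro \cite{LPS} have announced forthcoming work on this question, under the additional hypothesis that the varifold is minimal where it rests on $\partial M$; to our knowledge it has not appeared. Two other theories are close to ours. Z.~Wang \cite{Wang} treats varifolds for which $\partial M$ is an obstacle, so that no sheet ends on $\partial M$. G.~Wang and X.~Zhang \cite{WZcap} treat capillary hypersurfaces in a half-space whose singular set is $\Hc^{n-2}$-null.

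In a Euclidean half-space one can reflect $V$ and quote \cite{Wic}. In general the doubled metric is only Lipschitz, and the answer itself is different, because a sheet may leave $\partial M$ tangentially with a jump in its curvature.

\subsection{Main result}

\begin{definition}\label{def:reg}
A point $X\in\spt\|V\|$ is \emph{regular} if, near $X$, the support is a smooth properly embedded minimal hypersurface $\Sigma$ such that $\Sigma\cap\partial M=\partial\Sigma$ (possibly empty) and $\Sigma$ meets $\partial M$ orthogonally. It is a \emph{contact point} if $X\in\partial M$ and, in Fermi coordinates near $X$,
\[
V=\sum_{j=1}^Q|\graph u_j|,\qquad 0\le u_1\le\dots\le u_Q,
\]
where each $u_j$ is a $C^{1,1}$ function on a neighbourhood of $X$ in $\partial M$, vanishes at $X$, and has minimal graph over $\{u_j>0\}$. All other points of the support are \emph{singular}. We write $\reg V$ and $\sing V$ for the sets of regular and singular points.
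\end{definition}

\begin{definition}\label{def:classical}
Suppose that, near $X$, the support of $V$ is the union of finitely many embedded $C^{1,\alpha}$ hypersurfaces-with-boundary, for some $\alpha>0$, with a common boundary $\Gamma\ni X$. We call $X$ a \emph{classical singularity} in each of the following cases.
\begin{enumerate}[(a)]
\item $X\notin\partial M$, there are at least three hypersurfaces, and they meet only along $\Gamma$.
\item $\Gamma\subset\partial M$, the hypersurfaces are not all tangent to one hyperplane at $X$, and any two of them meet only along $\Gamma$ unless both are tangent to $\partial M$ at $X$.
\end{enumerate}
\end{definition}

\begin{theorem}[Regularity and compactness]\label{thm:main}
Consider the integral $n$-varifolds $V$ in $M$ with the following properties.
\begin{enumerate}
\item[(S1)] \emph{(stationarity)} $V$ is free-boundary stationary.
\item[(S2)] \emph{(stability)} For $\Sigma=\reg V$ and every $\varphi\in C^{0,1}_c(\Sigma)$,
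\[
\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)\big)\varphi^2+\int_{\partial\Sigma}\mathrm{II}_{\partial M}(\nu,\nu)\varphi^2\le\int_\Sigma|\nabla\varphi|^2 .
\]
\item[(S3)] \emph{(structure)} $V$ has no classical singularities.
\end{enumerate}
For each such $V$ we have $\dim_{\Hc}\sing V\le n-7$. The set $\sing V$ is empty if $n\le6$ and discrete if $n=7$.

Every sequence $V_k$ of such varifolds with locally bounded masses has a subsequence converging to a varifold $V$ that satisfies \emph{(S1)--(S3)}. Near each regular point of $V$ the convergence is smooth and graphical, up to the boundary and possibly with multiplicity. Near each contact point, $V_k$ is a sum of graphs over $\partial M$ that are bounded in $C^{1,1}$ and converge in $C^1$.
\end{theorem}

Here $\mathrm{II}_{\partial M}$ is taken with respect to the inward normal. Since $\reg V$ contains no contact points, (S2) is stability away from the touching set, as in \cite{GWZ}.

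\begin{corollary}\label{cor:smooth}
Suppose that $V$ satisfies \emph{(S1)--(S3)} and
\begin{enumerate}
\item[(S4)] $\|V\|(\{X\in\partial M:H_{\partial M}(X)\ne0\})=0$.
\end{enumerate}
Then $\spt\|V\|\setminus\sing V$ is a smooth embedded free-boundary minimal hypersurface, whose interior may touch $\partial M$. Under \emph{(S1)--(S4)}, the convergence in Theorem \ref{thm:main} is smooth away from $\sing V$, and the limit satisfies \emph{(S4)}.
\end{corollary}

\begin{remark}
Hypothesis (S3) holds whenever $\Hc^{n-1}(\sing V)=0$. The hypersurfaces in \cite[Theorem 1.1]{BLPS} satisfy (S1)--(S4), because stationarity and stability extend across a set of locally finite $\Hc^{n-2}$-measure \cite[Appendix B]{BLPS}. Corollary \ref{cor:smooth} therefore contains the regularity and convergence statements of that theorem. Our proof does not use them.
\end{remark}

\begin{remark}
The bound $n-7$ is attained by half of the Simons cone. The examples in Section \ref{sec:examples} show that (S3) cannot be dropped and that $C^{1,1}$ cannot be improved to $C^2$.
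\end{remark}

\subsection{Ideas of the proof}
Write points of $\R^{n+1}$ as $X=(y,x,t)\in\R^{n-1}\times\R\times\R$, and put
\[
\HH=\{t\ge0\},\qquad T=\{t=0\},\qquad L=\{x=t=0\}.
\]
Let $g_0$ be the Euclidean metric and $B_r(X)$ the Euclidean ball intersected with $\HH$, with $B_r=B_r(0)$. A \emph{book} is a nonzero free-boundary stationary integral cone in $(\HH,g_0)$ that is invariant along an $(n-1)$-dimensional subspace of $T$. After a rotation of $T$ it has the form
\begin{equation}\label{eq:book}
\bC=\sum_{i=1}^N|H_i|,\qquad H_i=\{(y,s\cos\alpha_i,s\sin\alpha_i):s\ge0\},\qquad\sum_{i=1}^N\cos\alpha_i=0,
\end{equation}
with $\alpha_i\in[0,\pi]$. The \emph{pages} $H_i$ need not be distinct, and the density at the origin is $N/2$. The book is \emph{horizontal} if it equals $\frac N2|T|$, \emph{vertical} if every $\alpha_i$ equals $\pi/2$, and \emph{flat} in either case. A non-flat book has pages in two different hyperplanes.

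\subsubsection{Sheeting with a small singular set}
Call $V$ \emph{tame} if it satisfies (S1), (S2) and $\Hc^{n-2}(\sing V)=0$. All metrics on subsets of $\HH$ are in Fermi form $dt^2+h_t$.

\begin{theorem}[Sheeting]\label{thm:sheeting}
Let $g_k\to g_0$ smoothly on $B_4$. Let $V_k$ be tame in $(B_4,g_k)$, and suppose that $V_k$ converges to a book $\bC$. Then $\bC$ is flat. For large $k$, $V_k$ has no singular points in $B_1$, and it is there a sum of ordered graphs over $\spt\|\bC\|$ that tend to zero in $C^{1,1}$.
\end{theorem}

The proof uses the De Giorgi method of Bellettini \cite{Bel}, with the boundary terms treated as in \cite{BLPS}. Since (S2) says nothing at contact points, we need a tilt function that vanishes on both the vertical and the horizontal hyperplane. Tilt functions vanishing on several hyperplanes were introduced by G.~Wang and X.~Zhang \cite{WZ,WZcap}; for two orthogonal hyperplanes we verify a simple one directly. For embedded hypersurfaces, Theorem \ref{thm:sheeting} gives a qualitative positive answer to \cite[Question 1.20]{BLPS}.

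\subsubsection{Reduction to books}
The main task is to show that (S1)--(S3) imply tameness. By \cite{Wic}, this can fail only on a closed set $\Bad\subset\partial M$. As in \cite{Wic}, we argue at the least density: among the books obtained by blowing up at points of $\Bad$, we take one with the fewest pages. Along the corresponding sequence, $V$ is close to a book at every point of $\Bad$ and at every smaller scale. Hence $d|A|$ is small, where $d=\dist(\cdot,\Bad)$.

\subsubsection{Excluding the book}
Suppose first that the book is not horizontal. We improve the smallness of $d|A|$ to $|A|\le Cd^{-3/4}$, by a weighted blow-up argument in the manner of Simon \cite{SimS}. The limit is a system of harmonic functions on the pages, solved by reflection as in \cite{SimC,Wic}. The weighted curvature bound replaces the $L^2$ non-concentration estimates of those papers, and it treats all multiplicities at once. The sheets are then $C^{1,1/4}$ up to $\Bad$, and we find either a classical singularity or a regular point.

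If the book is horizontal, $V$ is a sum of Lipschitz graphs vanishing on $\Bad$. The previous case shows that these graphs have no corners, and a viscosity argument then shows that they are $C^{1,1}$.

\subsubsection{Examples}\label{sec:examples}

\begin{example}
Every non-flat book satisfies (S1) and (S2), and is singular along $L$. So the condition $\Hc^{n-1}(\sing V)=0$ cannot be relaxed to local finiteness. The angles $\pi/3,\pi/3,\pi$ give a book whose support has only two sheets.
\end{example}

\begin{example}
Let $D\subset\R^2$ be the open unit disc and $M=(\R^2\setminus D)\times\R^{n-1}$. Extend a quarter of $\partial D$ by its two tangent half-lines, and take the product with $\R^{n-1}$. This hypersurface satisfies (S1)--(S3) and is not $C^2$.
\end{example}

\begin{example}
Stability has to be assumed on the whole regular set. Let $E$ be a compact subset of $D$ with positive capacity and $\Hc^1(E)=0$. Functions vanishing on $E$ satisfy a Poincar\'e inequality on $D$. Cover a catenoid by sufficiently small discs with bounded overlap, and delete a scaled copy of $E$ from each. What remains is stable, but its rescalings converge to a double plane non-graphically. Thus one cannot simply replace $\Hc^{n-2}$ by $\Hc^{n-1}$ in \cite[Theorem 1.1]{BLPS}, where removable points are allowed in the singular set.
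\end{example}

\subsection{Open questions and future directions}
As in \cite{Wic}, stationarity across the singular set is a hypothesis here. We do not decide whether it is automatic across an $\Hc^{n-1}$-null set \cite[Question 1.22]{BLPS}, and we do not treat immersions. Properties of the type (S1)--(S4), with lower-order terms in (S2), are established for stable Allen--Cahn limit-interfaces in \cite{LPS}. We do not pursue that application.

\section{Preliminaries and Notation}

\subsection{Constants and coordinates}
Positive constants $c,C$ may change from line to line and never depend on the index $k$ of a sequence. We pass to subsequences without relabelling. A set of negative dimension is empty.

Near $\partial M$ we work in Fermi charts with values in $\HH$, and distances are Euclidean. We write $\kappa$ for the $C^4$ distance from $g$ to $g_0$ on the ball under consideration; it will always be small. For $z\in T$ and $r>0$, let $V^{z,r}$ be the image of $V$ under $X\mapsto(X-z)/r$, with the rescaled metric. When the centres converge to $p\in\partial M$, we use a chart with $g(p)=g_0$, so that the rescaled metrics converge smoothly to $g_0$. At a contact point, $|A|$ denotes the essential upper limit of the norms of the second fundamental forms of the sheets.

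\subsection{Free-boundary stationary varifolds}
We use the following standard facts about varifolds satisfying (S1). See \cite{GLZ}, \cite[Section 5.2 and Appendix C]{BLPS} and \cite[Section 3]{LPS}.
\begin{enumerate}
\item[(F1)] For $z\in T$ let $\Theta(z,r)=\|V\|(B_r(z))/(\omega_nr^n)$. Then $\Theta(z,r)\le(1+C\kappa)\Theta(z,R)$ for $2r\le R$. The density $\Theta(z)$ exists, and it is upper semicontinuous under convergence of the centres in $T$, the varifolds and the metrics. Locally, $cr^n\le\|V\|(B_r(X))\le Cr^n$ for all $X$ in the support.
\item[(F2)] A sequence with locally bounded masses and smoothly converging metrics subconverges to an integral varifold satisfying (S1). The supports converge locally in the Hausdorff sense.
\item[(F3)] If $g=g_0$, the sum $\overline V$ of $V$ and its reflection in $T$ is stationary, and $V$ is a cone if $\Theta(0,\cdot)$ is constant. For a cone $\bC$ we have $\Theta\le\Theta(0)$ on $T$. Equality holds exactly on the \emph{spine} $S(\bC)$, the subspace of translations of $T$ that preserve $\bC$. A tangent cone to $\bC$ at $z\in T$ is invariant along $S(\bC)+\R z$.
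\item[(F4)] The boundary points at which all tangent cones have $\dim S(\bC)\le j$ form a set of Hausdorff dimension at most $j$.
\end{enumerate}
The multiplicity of $V$ is locally constant on $\reg V$. If $V$ is tame, the upper bound in (F1) gives Lipschitz cutoffs $\chi_j$ that vanish near $\sing V$, tend to $1$ elsewhere, and satisfy $\int|D\chi_j|^2\,d\|V\|\to0$ on compact sets.

\subsection{The interior theory}

\begin{theorem}[{\cite[Section 18]{Wic}}]\label{thm:interior}
On a manifold without boundary, let $g_k\to g$ smoothly, and let $V_k$ satisfy \emph{(S1)--(S3)} for $g_k$, with locally bounded masses. Then a subsequence converges to a varifold $V$ satisfying \emph{(S1)--(S3)} for $g$, smoothly and graphically near $\reg V$. Moreover $\dim_{\Hc}\sing V\le n-7$, and $\sing V$ is discrete if $n=7$.
\end{theorem}

This is stated in \cite{Wic} for a fixed metric. The constants in the sheeting and minimum distance theorems from which it is deduced depend on the metric only through local bounds, so the metrics may vary. We need only rescalings of a fixed metric.

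\section{Sheeting with a small singular set}

\subsection{The tilt function}
Write points of $\mathbb S^n$ as $\nu=(w,a,b)\in\R^{n-1}\times\R\times\R$. For a symmetric trace-free endomorphism $K$ of $T_\nu\mathbb S^n$ and a function $f$ on $\mathbb S^n$, put $\nabla_Kf=K\nabla f$ and $\Delta_Kf=\tr(K\,\nabla^2f\,K)$.

\begin{lemma}\label{lem:tilt}
There is a Lipschitz function $G:\mathbb S^n\to[0,2]$, even in each of $w,a,b$, that vanishes exactly at $\pm e_x$ and $\pm e_t$. Elsewhere it is smooth and satisfies $G|\nabla^2G|\le C$ and
\[
G\Delta_KG+|K|^2G^2\ge c|K|^2\qquad\text{for all }K.
\]
\end{lemma}

\begin{proof}
Let $f=ab$, $\Phi=(w,\sqrt\mu f)$ and $G_0=|\Phi|\le1$, with $\mu\in(0,\frac12]$ to be chosen. We have $\Delta_Kw=-|K|^2w$ and $\Delta_Kf=-2|K|^2f+2\nabla_Ka\cdot\nabla_Kb$. Hence, where $G_0>0$,
\[
\mathcal Q:=G_0\Delta_KG_0+|K|^2G_0^2=|\nabla_K\Phi|^2-|\nabla_KG_0|^2+\mu\big(2f\,\nabla_Ka\cdot\nabla_Kb-f^2|K|^2\big).
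\]
Rotate $\R^{n-1}$ so that $w=me_1$ with $m\ge0$ at the given point, and regard $m=w_1$ as a linear function. The vectors $e_2,\dots,e_{n-1}$ are tangent to the sphere there, and
\[
|\nabla_K\Phi|^2-|\nabla_KG_0|^2=\sum_{j=2}^{n-1}|Ke_j|^2+\mu\,\frac{|m\nabla_Kf-f\nabla_Km|^2}{m^2+\mu f^2}.
\]
Thus $\mathcal Q\ge\sum_j|Ke_j|^2+\mu\mathcal E(K)$, where
\[
\mathcal E(K)=\frac{|m\nabla_Kf-f\nabla_Km|^2}{m^2+f^2/2}+2f\,\nabla_Ka\cdot\nabla_Kb-f^2|K|^2
\]
is a quadratic form in $K$ with uniformly bounded coefficients.

The gradients of $a,b,m$ lie in the tangent $2$-plane $\Pi$ orthogonal to $e_2,\dots,e_{n-1}$. Write $K=K_0+K'$, where $K_0$ is the trace-free part of the compression of $K$ to $\Pi$. Then $K_0^2=\frac12|K_0|^2\,\mathrm{Id}_\Pi$, and $|K'|^2\le C\sum_j|Ke_j|^2$ because $\tr K=0$. With $\varsigma=a^2+b^2=1-m^2$, we have
\[
\nabla a\cdot\nabla b=-f,\qquad|\nabla f|^2=\varsigma-4f^2,\qquad\nabla f\cdot\nabla m=-2fm,\qquad|\nabla m|^2=\varsigma.
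\]
Therefore $|m\nabla f-f\nabla m|^2=\varsigma(m^2+f^2)$. Using $m^2+f^2/2\le1$ and $f^2\le\varsigma^2/4$, we get
\[
\mathcal E(K_0)=\frac{|K_0|^2}2\Big(\varsigma\,\frac{m^2+f^2}{m^2+f^2/2}-4f^2\Big)\ge\frac{|K_0|^2}2\Big(\varsigma-4f^2+\frac{\varsigma f^2}2\Big)\ge\frac{\varsigma|K_0|^2}{16}.
\]
By Young's inequality, $\mathcal Q\ge(c\mu\varsigma-C\mu^2)|K|^2$ for small $\mu$.

Finally let $G=G_0+\mu^{3/2}h(|w|)$, where $h$ is smooth with values in $[0,1]$, vanishes on $[0,\frac12]$, and equals $1$ on $[\frac34,1]$. Where $|w|\ge\frac34$ we have $\Delta_KG+|K|^2G\ge(\mu^{3/2}-C\mu^2)|K|^2$. Elsewhere $\varsigma\ge\frac7{16}$, and $\Delta_KG+|K|^2G\ge(c\mu/G_0-C\mu^{3/2})|K|^2$. The inequality follows for small $\mu$. The derivative bounds hold because $G_0$ is the norm of a smooth map.
\end{proof}

Let $V$ be tame in $B_4$ and $\Sigma=\reg V$. Apply the Gram--Schmidt process to the coordinate frame, which leaves $\partial_t$ unchanged, and regard the unit normal $\nu$ as a point of $\mathbb S^n$ through its components. Then $G=G(\nu)$ is a well-defined continuous function on $\spt\|V\|\setminus\sing V$, and it vanishes at contact points.

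On $\Sigma$ we have $\nabla\nu=-A+O(\kappa)$ and, by the Codazzi equation, $\Delta\nu=-|A|^2\nu+O(\kappa(1+|A|))$. So Lemma \ref{lem:tilt} gives, for small $\kappa$,
\begin{equation}\label{eq:G}
G\Delta G+|A|^2G^2\ge c|A|^2-C,\qquad|\nabla G|\le C(1+|A|)\qquad\text{on }\{G>0\}.
\end{equation}
Along $\partial\Sigma$ the conormal is $\partial_t$, and $b=0$. Differentiating the orthogonality condition gives $A(\partial_t,e)=O(\kappa)$ for unit vectors $e$ tangent to $\partial\Sigma$. Hence $\partial_tw$ and $\partial_ta$ are $O(\kappa)$. Since $G$ is even in $b$,
\begin{equation}\label{eq:Gbdry}
|\partial_tG|\le C\kappa\qquad\text{on }\partial\Sigma\cap\{G>0\}.
\end{equation}
For $0\le\psi\in C_c^{0,1}(\Sigma)$ we also have
\begin{equation}\label{eq:sob}
\int_{\partial\Sigma}\psi\le\int_\Sigma|\nabla\psi|+C\int_\Sigma\psi,\qquad\|\psi\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma\big(|\nabla\psi|+(1+|A|)\psi\big).
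\end{equation}
The first inequality is the divergence theorem for $\psi\nabla t$. The second follows from it and the Michael--Simon inequality \cite{MS}, since the Euclidean mean curvature of $\Sigma$ is at most $C(1+|A|)$.

\subsection{Caccioppoli-type inequality}

\begin{lemma}\label{lem:cacc}
If $\kappa$ and $\lambda>0$ are small, depending only on $n$, then for every $\varphi\in C_c^{0,1}(B_4)$,
\[
I:=\int_{\Sigma\cap\{G>\lambda\}}\Big(1-\frac\lambda G\Big)|A|^2\varphi^2\le C\mathcal R,\qquad\text{where }\mathcal R=\int_{\Sigma\cap\{G>\lambda\}}\big(\varphi^2+|\nabla\varphi|^2\big).
\]
\end{lemma}

\begin{proof}
Using the cutoffs $\chi_j$, we may assume that $\varphi$ vanishes near $\sing V$. Then $\zeta=(G-\lambda)_+\varphi$ has compact support in $\Sigma$, since $G=0$ at contact points. Put $J=\int_\Sigma|\nabla\zeta|^2$ and $J_\partial=\int_{\partial\Sigma}(G-\lambda)_+\varphi^2$. Integrating by parts and using \eqref{eq:G} and \eqref{eq:Gbdry},
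\[
J\le\int_{\{G>\lambda\}}\Big(1-\frac\lambda G\Big)(G^2-c)|A|^2\varphi^2+C(\mathcal R+\kappa J_\partial).
\]
On the other hand, (S2) gives
\[
\int_{\{G>\lambda\}}\Big(1-\frac\lambda G\Big)(G^2-\lambda G)|A|^2\varphi^2=\int_\Sigma|A|^2\zeta^2\le J+C(\mathcal R+\kappa J_\partial).
\]
For $\lambda\le c/4$ these two inequalities yield $I+J\le C(\mathcal R+\kappa J_\partial)$. The trace inequality in \eqref{eq:sob}, applied to $\zeta\varphi$, gives $J_\partial\le C(J+\mathcal R)$. For small $\kappa$ we can absorb this term.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sheeting}}
Write $\bC$ as in \eqref{eq:book}, and let $\Sigma_k=\reg V_k$.

\emph{Step 1: every page is vertical or horizontal.} Suppose that $\alpha_i\notin\{0,\pi/2,\pi\}$. Choose a smooth even function $f$ on $\mathbb S^n$ that equals $1$ at the normals of $H_i$. We require it to vanish near the normals of the other pages, near $\{b=0\}$ and near $\{G=0\}$. Then $f(\nu)$ vanishes near $\partial\Sigma_k$ and near the contact points. The multiplicities of $V_k$ are locally uniformly bounded by (F1). So for a $C^1$ field $Y$ with compact support in $B_1$, Lemma \ref{lem:cacc} gives
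\[
\Big|\int f(\nu)\operatorname{div}_{\Sigma_k}Y\,d\|V_k\|\Big|=\Big|\int\langle\nabla(f(\nu)),Y\rangle\,d\|V_k\|\Big|\le C\|Y\|_{L^2(\|V_k\|)}.
\]
In the limit, $|\int_LY\cdot(0,\cos\alpha_i,\sin\alpha_i)\,d\Hc^{n-1}|\le C\|Y\|_{L^2(\|\bC\|)}$. This fails for fields concentrating near $L$.

\emph{Step 2: $G\to0$ uniformly in $B_2$.} Fix a small $\lambda>0$, and set
\[
\lambda_l=(1-2^{-l-1})\lambda,\qquad E_l=\Sigma_k\cap B_{2+2^{-l}}\cap\{G>\lambda_l\},\qquad a_l=\Hc^n(E_l).
\]
Lemma \ref{lem:cacc} at level $\lambda_l$ gives $\int_{E_{l+1}}(1+|A|^2)\le C^{l+1}a_l$. Let $\psi$ be the product of a spatial cutoff and a Lipschitz function of $G$, equal to $1$ on $E_{l+2}$ and to $0$ outside $E_{l+1}$. By \eqref{eq:G} and \eqref{eq:sob}, again using the cutoffs $\chi_j$,
\[
a_{l+2}^{(n-1)/n}\le C^{l+1}\int_{E_{l+1}}(1+|A|)\le C^{l+1}a_l,\qquad C=C(n,\lambda).
\]
Hence $a_l\to0$ if $a_0$ is small enough. This is the case for large $k$, by Step 1 and varifold convergence. So $G\le\lambda$ in $B_2$ for large $k$.

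\emph{Step 3: graphical decomposition.} By Step 2, the non-singular part of the support in $B_2$ splits into two relatively open and closed sets, on which the tangent planes are almost horizontal and almost vertical. Let $V_k^h$ and $V_k^v$ be the corresponding parts of $V_k$. Each satisfies (S1), by the cutoffs $\chi_j$. They converge to the horizontal and vertical parts of $\bC$, and so do their supports. On $T$, the non-singular points of $V_k^h$ are contact points and those of $V_k^v$ are regular.

Project $V_k^h$ to $T$. The projection $E$ of its singular set is closed and $\Hc^{n-2}$-null, so its complement is connected. The number of sheets over this complement, counted with multiplicity, is locally constant and hence constant. The ordered heights are locally $C^{1,1}$ with gradient $o(1)$. Their graphs have mean curvature $O(\kappa)$ almost everywhere, and are minimal where the heights are positive.

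Since $\Hc^{n-1}(E)=0$, the heights extend across $E$ as Lipschitz functions. The weak form of their equation extends too, by cutoffs whose gradients tend to zero in $L^1$. They therefore belong to $W^{2,p}$ for all finite $p$, and Lemma \ref{lem:obstacle} applies. That lemma for the sheets touching $T$, and Schauder estimates for the others, show that they tend to zero in $C^{1,1}$.

In the same way, $V_k^v$ is a sum of ordered Lipschitz graphs over $\{x=0\}$. They solve the minimal surface equation weakly with its natural boundary condition, so they are smooth up to $T$ and tend to zero smoothly; see \cite[Appendix A]{BLPS}.

A graph of the first kind and one of the second would intersect above every small $y\in\R^{n-1}$. Each point of intersection would be singular, contradicting $\Hc^{n-2}(\sing V_k)=0$. So only one kind occurs, and $\bC$ is flat. By the strong maximum principle and the Hopf lemma, every point of the support in $B_1$ is regular or a contact point. \qed

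\subsection{Limits of tame varifolds}

\begin{lemma}\label{lem:double}
Let $W$ satisfy \emph{(S1)} and \emph{(S2)} in $(\HH,g_0)$, and have no interior classical singularities. Suppose that no singular point of $W$ on $T$ has a book as a tangent cone. Then $\dim_{\Hc}\sing W\le n-7$. If in addition $W$ is a cone but not a book, then $\dim S(W)\le n-7$.
\end{lemma}

\begin{proof}
Near a contact point, $W$ is a multiple of $|T|$, by Lemma \ref{lem:obstacle} with $\kappa=0$. Near a regular boundary point, the double $\overline W$ is smooth. Conversely, $W$ has a flat book as its tangent cone at each regular point of $\overline W$ on $T$. Hence $\sing W=\HH\cap\sing\overline W$.

Each component of $\reg\overline W$ either lies in $T$ or contains no contact points. So $\reg\overline W$ is stable, by (S2) applied to its two halves. Suppose that $\overline W$ has a classical singularity with common boundary $\Gamma$. A point of $\Gamma\setminus T$ would give an interior classical singularity of $W$. If $\Gamma\subset T$, then $W$ has a singular point with a book as its tangent cone. Both are excluded, so Theorem \ref{thm:interior} applies to $\overline W$. A cone that is not a book is singular along its spine.
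\end{proof}

\begin{proposition}\label{prop:tame}
Let $V_k\to V$, where the $V_k$ are tame, either in $M$ or in an open subset of $\HH$ with smoothly converging metrics. Then $V$ satisfies \emph{(S1)--(S3)}, and the bounds on $\sing V$ and the convergence statements of Theorem \ref{thm:main} hold. No singular boundary point of $V$ has a book as a tangent cone.
\end{proposition}

\begin{proof}
In the interior we apply Theorem \ref{thm:interior}. Suppose that $V^{z,r_j}$ converges to a book, where $z\in T$ and $r_j\to0$. By Theorem \ref{thm:sheeting} and a diagonal argument, the book is flat, and for some $j$ and all large $k$ the varifold $V_k^{z,r_j}$ is a sum of graphs bounded in $C^{1,1}$. Passing to the limit, $z$ is regular or a contact point, and the convergence near $z$ is as claimed. This applies at every non-singular boundary point. In particular the convergence is smooth near $\reg V$, so (S2) passes to the limit.

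Every tangent cone $\bC$ of $V$ at a boundary point is itself a limit of tame varifolds. By the previous paragraph it satisfies the hypotheses of Lemma \ref{lem:double}. At a singular point $\bC$ is not a book, so $\dim S(\bC)\le n-7$. Now (F4) gives $\dim_{\Hc}\sing V\le n-7$, and (S3) follows.

Let $n=7$, and suppose that singular points $X_j$ accumulate at $z\in T$. Rescale about $z$ by $|X_j-z|$. The limit cone has a singular point on the unit sphere, because the convergence is graphical near its other points. It then has a singular ray, contrary to Lemma \ref{lem:double}.
\end{proof}

\section{Reduction to books}\label{sec:reduction}

In Sections \ref{sec:reduction}--\ref{sec:parallel} we fix $V$ satisfying (S1)--(S3). Let $\Bad$ be the closed set of points that have no neighbourhood in which $V$ is tame. Then $V$ is tame in $M\setminus\Bad$, and $\Bad\subset\partial M$ by Theorem \ref{thm:interior}. We suppose that $\Bad\ne\emptyset$ and seek a contradiction.

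A \emph{blow-up} is a limit $W$ of rescalings of $V$, with centres in $\Bad$ converging in $\partial M$ and with scales tending to zero. We allow the rescalings to be composed with linear maps of $T$ that tend to the identity. We may assume that the rescaled copies of $\Bad$ converge locally to a closed set $Z\subset T$, which contains $0$. Proposition \ref{prop:tame} applies in $\HH\setminus Z$. By a diagonal argument, the tangent cones of $W$ at points of $Z$ are blow-ups.

\begin{lemma}\label{lem:nobook}
Suppose that a blow-up $W$ is a cone, and that none of its tangent cones at points of $Z$ is a book. Then $W$ is tame and $\dim S(W)\le n-7$.
\end{lemma}

\begin{proof}
The tangent cone at a regular boundary point is a book, so $\reg W\subset\HH\setminus Z$. Proposition \ref{prop:tame} therefore gives all the hypotheses of Lemma \ref{lem:double}. Since $0\in Z$, $W$ is not a book.
\end{proof}

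Let $N$ be the least number of pages of a book that is a blow-up, with $N=\infty$ if there is none.

\begin{lemma}\label{lem:density}
We have $\Theta\ge N/2$ on $\Bad$. In particular $N<\infty$.
\end{lemma}

\begin{proof}
The set $U=\{\Theta<N/2\}$ is open in $\partial M$. Let $\bC$ be a tangent cone at a point of $U\cap\Bad$. Its tangent cones at points of $Z$ are blow-ups of density less than $N/2$, so they are not books. Hence $\dim S(\bC)\le n-7$ by Lemma \ref{lem:nobook}, and $\dim_{\Hc}(U\cap\Bad)\le n-7$ by (F4). But then $V$ is tame near each point of $U$, so $U\cap\Bad=\emptyset$.
\end{proof}

Let $V_k$ be any sequence of rescalings whose limit $\bC_0$ is a blow-up and a book with $N$ pages. Write $g_k$ and $\Bad_k\ni0$ for the rescaled metrics and the rescaled copies of $\Bad$, and from now on put
\[
\Sigma_k=\spt\|V_k\|\setminus\Bad_k,\qquad d=\dist(\cdot,\Bad_k).
\]
A \emph{zoom} is a subsequential limit of $V_k^{z_k,r_k}$, where the centres $z_k\in\Bad_k$ and the scales $r_k>0$ are bounded. Every zoom is a blow-up.

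\begin{lemma}\label{lem:zoom}
Every zoom $\bC$ is a book with $N$ pages, and $Z\subset S(\bC)$, with equality if $\bC$ is not flat. The convergence is graphical away from $Z$. For each $R$, the set $\Sigma_k\cap B_R$ has no singular points for large $k$, and $\sup_{\Sigma_k\cap B_R}d|A|\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:density} and upper semicontinuity, the limit of $z_k$ lies in $S(\bC_0)$. So zooms with scales bounded below equal $\bC_0$. For arbitrary scales, (F1) traps all mass ratios of $\bC$ at the origin between $N/2$ and $N/2$. Thus $\bC$ is a cone of density $N/2$. Its density at points of $Z$ is at least $N/2$, so $Z\subset S(\bC)$.

If $\bC$ is not a book, it is tame by Lemma \ref{lem:nobook}, since it is its own tangent cone at each point of $Z$. Fix a metric for local varifold convergence. The books with $N$ pages form a compact set, and tame cones that are not books stay at a distance at least $2\delta_0>0$ from this set. Otherwise Theorem \ref{thm:sheeting} would show that some of them are non-singular at the vertex, and hence flat books. Now the curve $r\mapsto V_k^{z_k,r}$ is continuous, and at $r=1$ it tends to $\bC_0$. If some zoom were not a book, an intermediate scale would give a zoom at distance exactly $\delta_0$ from the books with $N$ pages. This is impossible.

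If $\bC$ is not flat, Proposition \ref{prop:tame} shows that its spine lies in $Z$. So, in every case, $\bC$ coincides near each point of its support outside $Z$ with a multiple of a hyperplane or with a flat book. By Theorems \ref{thm:sheeting} and \ref{thm:interior}, the convergence is graphical there and the curvature tends to zero. For the last assertion, given $X_k\in\Sigma_k\cap B_R$, take the zoom with scale $d(X_k)$ centred at a nearest point of $\Bad_k$.
\end{proof}

\section{Boundary-transversal books}

\begin{proposition}\label{prop:transversal}
Every blow-up that is a book with $N$ pages is horizontal.
\end{proposition}

Throughout this section we suppose that $\bC_0$ is not horizontal, and write it as in \eqref{eq:book}. Its spine is $L$. The graph of a function $u(y,s)$ over the hyperplane containing $H_i$ is the set of points
\[
(y,\ s\cos\alpha_i-u\sin\alpha_i,\ s\sin\alpha_i+u\cos\alpha_i).
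\]

\subsection{Graphical representation}

\begin{lemma}\label{lem:graphs}
Let $R>0$ and $0\le\tau_k\to0$. Suppose that every zoom with centres in $B_{4R}$ and scales $r_k\ge\tau_k$ equals $\bC_0$. Then the following statements hold in $B_R$ for large $k$.
\begin{enumerate}[(a)]
\item There is a function $\gamma_k(y)$, with $\gamma_k(0)=0$ and Lipschitz constant $o(1)$, such that $\Bad_k$ lies within distance $\tau_k$ of $\Gamma_k=\{(y,\gamma_k(y),0)\}$.
\item Put $\varrho_i=s-\gamma_k(y)\cos\alpha_i$ and $\Omega_i=\{\varrho_i>4\tau_k\}$. Then $V_k$ is the sum of a varifold of mass $O(\tau_k)$ and the graphs of $N$ locally $C^{1,1}$ functions $u_i$ on $\Omega_i$. These functions tend to zero in $C^1$ and are ordered when their pages coincide. On the graph of $u_i$ we have $d\ge\varrho_i/4$.
\item If $\bC_0$ is not flat, then $\Gamma_k$ lies within distance $\tau_k$ of $\Bad_k$, and $u_i=-\gamma_k\sin\alpha_i+O(\tau_k)$ on $\partial\Omega_i$.
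\item If $\bC_0$ is vertical, let $Z_k$ be the projection of $\Bad_k$ to $L$. The graphs extend over all $(y,t)$ with $t\ge0$ at distance more than $\tau_k$ from $Z_k$, and there $\partial_tu_i=0$ when $t=0$. If $(y,0)\in Z_k$, then $u_i-u_j=O(\tau_k)$ at $(y,4\tau_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each uniform estimate below is obtained by taking a zoom along a sequence of points at which it would fail, and applying Lemma \ref{lem:zoom}.

Choose a maximal $\tau_k$-separated subset of $\Bad_k\cap B_{4R}$ containing $0$, or the whole set if $\tau_k=0$. Call its points marked. Two marked points satisfy $|x-x'|\le o(1)|y-y'|$, since $Z\subset L$ for the zoom whose scale is their distance. Lipschitz extension gives (a). In a zoom centred at marked points, $\Gamma_k$ converges to $L$.

Suppose that $\bC_0$ is not flat. If $X\in\Gamma_k\cap B_{2R}$ had $d(X)>\tau_k$, we could zoom with scale $d(X)$ at a marked point within $2d(X)$ of $X$, and obtain a point of $L\setminus Z$. So each such $X$ lies within $\tau_k$ of $\Bad_k$, and within $2\tau_k$ of a marked point. Now let $\tau_k\le r\le R$ with $r>0$, and consider the part of $B_{8r}(X)$ at distance at least $r$ from $\Gamma_k$. There $V_k$ consists of $N$ graphs over the pages of $X+\bC_0$, with slope $o(1)$ and height $o(r)$. Once the graphs over equal pages are ordered, these local functions agree on overlaps. They define the $u_i$, and (c) holds. The rest of the support lies within $8\tau_k$ of $\Gamma_k$, so its mass is $O(\tau_k)$ by (F1).

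Suppose that $\bC_0$ is vertical. Let $(y,t)$ have distance $r>\tau_k$ from $Z_k$, attained at the projection of $z\in\Bad_k$. Consider the zooms at $z$ with scales at least $r$. They show that, over a neighbourhood of $(y,t)$, $V_k$ consists of exactly $N$ graphs, with slope $o(1)$ and with height $o(r)$ relative to $z$. We order them as before. In Fermi coordinates orthogonality reads $\partial_tu_i=0$, so (d) holds. What is left after removing the graphs over $\Omega_i$ lies within $2\tau_k$ of $\Bad_k$, or on the graphs over $\{t\le4\tau_k\}$. It has mass $O(\tau_k)$.

In both cases, (a) gives $d\ge\varrho_i/2-\tau_k\ge\varrho_i/4$ on the graph over $\Omega_i$.
\end{proof}

\subsection{The linearised problem}

\begin{lemma}\label{lem:linear}
Let $0<\eps_k\to0$ and $R_k\to\infty$. Suppose that
\begin{enumerate}[(i)]
\item $\|g_k-g_0\|_{C^4(B_R)}=o(\eps_k)$ for every $R$;
\item every zoom with scales $r_k\ge\eps_k^2$ equals $\bC_0$;
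\item $|A|\le C\eps_kd^{-5/4}(1+|X|)^{1/2}$ on $\Sigma_k\cap B_{R_k}$.
\end{enumerate}
Then $|A|(X_k)=o(\eps_k)$ for every bounded sequence $X_k\in\Sigma_k$ with $d(X_k)\ge\frac12$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Apply Lemma \ref{lem:graphs} with $\tau_k=\eps_k^2$, on radii that tend to infinity slowly. Let $Z\subset L$ be the limit of $\Bad_k$.

\emph{Step 1: compactness.} Let $\ell_i$ be the affine function tangent to $u_i$ at $(y,s)=(0,1)$, and put $v_i^k=(u_i-\ell_i)/\eps_k$. By (i) and (iii), on bounded sets and for large $k$,
\[
|D^2v_i^k|\le C\varrho_i^{-5/4}(1+|y|+|s|)^{1/2}.
\]
Integrate from $(0,1)$ up to the level $\varrho_i=R$, then along that level, and then down in $s$. For $R\ge1$ this gives
\begin{equation}\label{eq:Dv}
|Dv_i^k|\le CR^{1/2}\varrho_i^{-1/4}\qquad\text{on }\Omega_i\cap\{|(y,s)|<R\}.
\end{equation}
So the $v_i^k$ are locally bounded in $C^{0,3/4}$, up to $\partial\Omega_i$. They converge to functions $v_i$ on $\{s\ge0\}$, locally uniformly up to the boundary, and their gradients converge in $L^2$ on bounded sets. The Euclidean mean curvature of each graph is $o(\eps_k)$ almost everywhere, locally in $\{s>0\}$. Hence $v_i$ is harmonic. Moreover $|v_i|\le C(1+|y|+s)^{5/4}$, and $v_i$ and $Dv_i$ vanish at $(0,1)$.

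\emph{Step 2: there is a function $f$ on $L$ such that $v_i-f\sin\alpha_i$ is affine on $L$ for every $i$.} Suppose that $\bC_0$ is not flat. By Lemma \ref{lem:graphs}(c), on $\partial\Omega_i$ we have
\[
m_i\gamma_k(y)+\ell_i(y,0)+\eps_kv_i^k=O(\eps_k^2),\qquad m_i=\sin\alpha_i+\partial_s\ell_i\cos\alpha_i\to\sin\alpha_i.
\]
Choose $j$ with $\sin\alpha_j>0$. The relation for $j$ shows that
\begin{equation}\label{eq:gamma}
\gamma_k\text{ differs from an affine function by }O(\eps_k)\text{ on bounded sets.}
\end{equation}
Eliminating $\gamma_k$, we see that the boundary values of $v_i^k-(m_i/m_j)v_j^k$ differ by $o(1)$ from an affine function of $y$. So $f=v_j/\sin\alpha_j$ has the required property.

Suppose that $\bC_0$ is vertical. Fix $i<j$, and write
\[
0\le u_j-u_i=\ell+\eps_k(v_j^k-v_i^k),\qquad\ell=\ell_j-\ell_i.
\]
This function is $O(\eps_k^2)$ at $(0,4\tau_k)$ and non-negative on $\{t=4\tau_k\}$. Hence $\ell(0)$ and $D_y\ell$ are $O(\eps_k)$. By Lemma \ref{lem:graphs}(d), $v_j-v_i$ agrees on $Z$ with an affine function. If $Z=L$, we are done.

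If $Z\ne L$, then near each point of $L\setminus Z$ the functions $v_i^k,v_j^k$ are bounded in $C^{1,1}$ up to $t=0$, by (iii). There $\partial_tu_i=\partial_tu_j=0$, so $\partial_t\ell=O(\eps_k)$ as well. Thus $(u_j-u_i)/\eps_k$ converges to a non-negative harmonic function $w$, locally of class $C^{0,3/4}$ up to $L$. It satisfies $w=0$ on $Z$ and $\partial_tw=0$ on $L\setminus Z$. By Lemma \ref{lem:slit}, $w=0$, so $v_j-v_i$ is affine. In both cases we take $f=v_1$.

\emph{Step 3: the function $\Psi=\sum_iv_i\sin\alpha_i$ has constant normal derivative on $L$.} Let $\psi(y,s)$ be smooth, compactly supported, independent of $s$ for small $|s|$, and such that $\int\psi(y,0)\,dy=0$. Choose $\varphi\in C_c^\infty(\HH)$ equal to $\psi(y,0)$ near $L$, and equal to $\psi(y,s)$ near each page, in the coordinates of that page. Apply (S1) to $\varphi\,\partial_x$. Replacing $g_k$ by $g_0$ and discarding the part of mass $O(\eps_k^2)$ costs $o(\eps_k)$. Since $x=s\cos\alpha_i-u_i\sin\alpha_i$ on the $i$-th graph, we obtain
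\[
\sum_i\int_{\Omega_i}D\psi\cdot F_i(Du_i)=o(\eps_k),
\]
where
\begin{align*}
F_i(q)&=\sqrt{1+|q|^2}\Big(\mathrm{Id}-\frac{q\otimes q}{1+|q|^2}\Big)(e_s\cos\alpha_i-q\sin\alpha_i)\\
&=e_s\cos\alpha_i-q\sin\alpha_i+O(|q|^2).
\end{align*}
Both $Du_i$ and $D\ell_i$ tend to zero uniformly, so
\[
F_i(Du_i)=F_i(D\ell_i)-\eps_k\sin\alpha_i\,Dv_i^k+o(\eps_k)|Dv_i^k|.
\]
We claim that the constant vector $F_i(D\ell_i)$ contributes $o(\eps_k)$. Indeed, $\int_{\Omega_i}\partial_s\psi=-\int\psi(y,0)\,dy=0$. Also
\[
\int_{\Omega_i}D_y\psi=-\cos\alpha_i\int\gamma_k(y)\,D_y\psi(y,0)\,dy=O(\eps_k),
\]
by \eqref{eq:gamma} and $\int\psi(y,0)\,dy=0$ in the non-flat case, and trivially in the vertical case. The $y$-components of $F_i(D\ell_i)$ tend to zero, which proves the claim.

Dividing by $\eps_k$, we get $\int_{\{s>0\}}D\psi\cdot D\Psi=0$. Functions that are independent of $s$ near $L$ are dense in $W^{1,2}$. So there is a constant $\beta$ such that $\Psi-\beta s$ satisfies the Neumann condition weakly.

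\emph{Step 4: conclusion.} By even reflection, $\Psi$ extends to an entire harmonic function. By Step 2, the function $v_i-\Psi\sin\alpha_i/\sum_j\sin^2\alpha_j$ is affine on $L$, so it extends as well, by odd reflection. Thus each $v_i$ is an entire harmonic function of subquadratic growth. It is affine, and it vanishes by the normalisation at $(0,1)$.

The points $X_k$ converge to a point outside $Z$. In a fixed neighbourhood of this point, $u_i-\ell_i=o(\eps_k)$ in $C^1$, up to $t=0$ in the vertical case. For a sheet that is minimal there, the interior or Neumann Schauder estimate and (i) give $|D^2u_i|=o(\eps_k)$ near $X_k$. Any other sheet lies over a horizontal page and touches $T$ nearby. For it, Lemma \ref{lem:obstacle} and (i) give the same bound.
\end{proof}

\subsection{A weighted curvature estimate}
Let $\mathcal P$ be the finite set of hyperplanes that contain a page of $\bC_0$. For $X\in\Sigma_k$, let $\vartheta(X)$ be the distance in the Grassmannian from $T_X\Sigma_k$ to $\mathcal P$. By Lemma \ref{lem:zoom} we can choose $\eta_k\to0$ so slowly that, in $B_{10}$,
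\begin{equation}\label{eq:eta}
d|A|\le\eta_k^{10},\qquad\kappa\le\eta_k^{10},\qquad\vartheta\le\eta_k^2\ \text{ where }d\ge\eta_k.
\end{equation}
Call a point of $\Sigma_k$ \emph{tilted} if $\vartheta\ge\eta_k$ there.

\begin{lemma}\label{lem:weighted}
Let $z_k\in\Bad_k\cap B_3$ and $0<\delta_k\le1$, and put $\sigma(X)=\delta_k+|X-z_k|^2$. Suppose that $d\le8\sigma$ at every tilted point of $B_1(z_k)$. Then:
\begin{enumerate}[(a)]
\item every zoom with centres $z_k'$ and scales $r_k\ge c\,\sigma(z_k')$, for a fixed $c>0$, equals $\bC_0$;
\item for large $k$, we have $|A|\le\eta_k^2\,\sigma^{1/4}d^{-5/4}$ on $\Sigma_k\cap B_1(z_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $r_k\to0$. Since the zoom is a cone, it does not change if we multiply $r_k$ by factors tending to infinity sufficiently slowly. So we may also assume that $\sigma(z_k')=o(r_k)$.

Let $r_k\le r_k'\to0$. For each $R$, the tilted points of $B_{Rr_k'}(z_k')$ satisfy $d=o(r_k')$. So the zoom with scales $r_k'$ is either horizontal or has all its pages in hyperplanes of $\mathcal P$. There are finitely many such books with $N$ pages, and $\bC_0$ is one of them. The continuous curve $r\mapsto V_k^{z_k',r}$, $r_k\le r\le1$, therefore stays in an arbitrarily small neighbourhood of a finite set when $k$ is large. It is near $\bC_0$ at $r=1$, and hence throughout.

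(b) The supremum $\Lambda_k$ of $|A|\,d^{5/4}\sigma^{-1/4}$ over $\Sigma_k\cap B_1(z_k)$ is finite by \eqref{eq:eta}. Suppose that $\Lambda_k>\eta_k^2$ along a subsequence. Choose $X_k$ at which this quantity exceeds $\Lambda_k/2$, and put
\[
r_k=d(X_k),\qquad\eps_k=r_k|A|(X_k),\qquad\theta_k=\sigma(X_k)/r_k.
\]
Then $\eps_k\le\eta_k^{10}$ and $\eps_k\theta_k^{-1/4}\ge\eta_k^2/2$. Also $r_k\le|X_k-z_k|$ and $|X_k-z_k|^2\le\theta_kr_k$. Hence
\begin{equation}\label{eq:theta}
r_k\le|X_k-z_k|\le\theta_k\le16\eps_k^4\eta_k^{-8}\le16\eps_k^3.
\end{equation}
Rescale by $r_k$ about a point of $\Bad_k$ nearest to $X_k$. Compose with a linear map of $T$, tending to the identity, that makes the metric Euclidean at the origin. Denote the new coordinates by $Y$. Since $r_k^2\le\sigma(X_k)$, we have
\[
\sigma\le C\sigma(X_k)(1+|Y|)^2=Cr_k\theta_k(1+|Y|)^2.
\]
By (a) and \eqref{eq:theta}, the new sequence converges to $\bC_0$ and satisfies (ii) of Lemma \ref{lem:linear}. It satisfies (iii) by the choice of $X_k$. Its metrics differ from $g_0$ by $O(r_k)=O(\eps_k^3)$ on bounded sets, so it satisfies (i). But at the image of $X_k$ the distance $d$ tends to $1$ and the curvature equals $\eps_k$. This contradicts Lemma \ref{lem:linear}.
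\end{proof}

\begin{lemma}\label{lem:notilt}
For large $k$ there are no tilted points in $B_2$.
\end{lemma}

\begin{proof}
Suppose that $X^*\in B_2$ is tilted, for infinitely many $k$. Let $X_0$ maximise $\sqrt{d(X)}-|X-X^*|$ among the tilted points of $\overline{B_5}$. The maximum is attained, because only points with $d\ge d(X^*)$ compete and $\vartheta$ is continuous on $\Sigma_k$. Put $\delta_k=d(X_0)$, and let $z_k\in\Bad_k$ be nearest to $X_0$. By \eqref{eq:eta}, $\delta_k\le\eta_k$ and $|X_0-X^*|\le\sqrt{\eta_k}$. Every tilted point $X\in B_1(z_k)$ satisfies
\[
\sqrt{d(X)}\le\sqrt{\delta_k}+|X-X_0|\le2\sqrt{\delta_k}+|X-z_k|,
\]
so $d(X)\le8\sigma(X)$. Thus Lemma \ref{lem:weighted} applies.

For large $k$, every $X\in\Sigma_k\cap B_{1/2}(z_k)$ with $\sigma(X)\le2d(X)$ can be joined to a point $X'$ with $2d(X)\le d(X')\le5d(X)$, by a path in a sheet of $\Sigma_k$ that has length at most $4d(X)$ and on which $d\ge d(X)/2$. To see this, zoom with scale $d(X)$ at a point of $\Bad_k$ nearest to $X$. By Lemma \ref{lem:weighted}(a) the limit is $\bC_0$, and $Z\subset L$. In the limit we move a distance $3$ along a page in the direction of increasing $s$, which does not decrease the distance to $Z$. Graphical convergence gives the path.

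Iterate this from $X_0$, and stop when $d_j=d(X_j)$ first exceeds $1/200$. We have $d_{j+1}\ge2d_j$ and $|X_j-z_k|\le5d_j$, so the condition $\sigma(X_j)\le2d_j$ holds until we stop. By Lemma \ref{lem:weighted}(b), the tangent plane turns along the whole path by at most
\[
C\eta_k^2\sum_j\Big(\Big(\frac{\delta_k}{d_j}\Big)^{1/4}+d_j^{1/4}\Big)+C\kappa\le C\eta_k^2.
\]
At the last point $\vartheta\le\eta_k^2$, by \eqref{eq:eta}. Hence $\vartheta(X_0)\le C\eta_k^2<\eta_k$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transversal}}
By Lemma \ref{lem:notilt}, the hypothesis of Lemma \ref{lem:weighted} holds for every choice of $z_k\in\Bad_k\cap B_1$ and of $\delta_k$. Part (a) shows that all zooms centred in $B_1$ equal $\bC_0$, so Lemma \ref{lem:graphs} applies with $\tau_k=0$ and $R=\frac14$. Given $X\in\Sigma_k\cap B_{1/2}$, use part (b) with $z_k$ nearest to $X$ and $\delta_k=d(X)^2$. For large $k$ we obtain
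\[
|A|\le d^{-3/4}\qquad\text{on }\Sigma_k\cap B_{1/2}.
\]
Fix such a $k$. Near the origin, $V_k$ is the sum of the graphs of the $u_i$, and $|D^2u_i|\le C\varrho_i^{-3/4}$. So each $u_i$ is $C^{1,1/4}$ up to $\partial\Omega_i$.

Suppose that $\bC_0$ is not flat. The graphs have the common boundary $\Gamma_k\subset T$. One of them is transversal to $T$, so $\Gamma_k$ is of class $C^{1,1/4}$ by the implicit function theorem. Their tangent half-planes at $0$ are close to the pages of $\bC_0$, and so do not lie in one hyperplane. Two graphs with different tangent half-planes meet near $0$ only along $\Gamma_k$. Two graphs with the same tangent half-plane, not contained in $T$, are ordered and minimal near $0$. By the strong maximum principle they coincide there, or meet only along $\Gamma_k$. Thus $0$ is a classical singularity, contrary to (S3).

Suppose that $\bC_0$ is vertical. Put $w=u_N-u_1\ge0$, so that $w(0)=0$. If $w\equiv0$ near $0$, then $V_k$ is a multiple of a single $C^{1,1/4}$ graph. By (S1) this graph solves the minimal surface equation with its natural boundary condition. It is therefore smooth, which contradicts $0\in\Bad_k$.

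Otherwise $w>0$ for $t>0$, by the strong maximum principle. Subtracting the equations of $u_N$ and $u_1$ gives a linear equation for $w$ whose lower-order coefficients are $O(t^{-3/4})$. By Lemma \ref{lem:hopf}, $\partial_tw>0$ near $0$. But $\partial_tw=0$ on $L\setminus Z_k$, so $Z_k$ contains a neighbourhood of $0$ in $L$. All the graphs then have a common boundary near $0$, and they are not all tangent at $0$. Any two of them coincide or are disjoint in $\{t>0\}$. Again $0$ is a classical singularity. \qed

\section{Boundary-parallel books}\label{sec:parallel}

\begin{proposition}\label{prop:parallel}
No blow-up that is a book with $N$ pages is horizontal.
\end{proposition}

\begin{proof}
Suppose that $N=2Q$ and $V_k\to Q|T|$, as in Section \ref{sec:reduction}.

\emph{Step 1: Lipschitz graphs.} By Lemma \ref{lem:zoom} and Proposition \ref{prop:transversal}, every zoom equals $Q|T|$. Given $p\in T\cap B_2\setminus\Bad_k$, consider the zooms with scales at least $d(p)$, centred at a nearest point of $\Bad_k$. They show that, over a neighbourhood of $p$, $V_k$ consists of exactly $Q$ ordered $C^{1,1}$ graphs, with slope $o(1)$ and height $o(d(p))$. These graphs are minimal where the heights are positive. Over a point of $\Bad_k$, the support contains only that point. Extend the heights by zero on $\Bad_k$. We obtain functions $0\le u_1\le\dots\le u_Q$ with Lipschitz constant $o(1)$.

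By Lemma \ref{lem:density} and (F1), for large $k$,
\begin{equation}\label{eq:Q}
Q\le\Theta<Q+\tfrac12\qquad\text{on }\Bad_k\cap B_2.
\end{equation}
So the multiplicity is $Q$ at $\Hc^n$-almost every point of $\Bad_k\cap B_2$, and $V_k=\sum_j|\graph u_j|$ there. Fix such a $k$.

\emph{Step 2: no smooth function with nonzero gradient touches any $u_j$ from below at a point $z\in\Bad_k\cap B_2$.} Suppose that one does; then it also touches $u_Q$. Let $W$ be a tangent cone at $z$, in a chart with $g(z)=g_0$, and let $w$ be the corresponding limit of the rescalings of $u_Q$. The graph of $w$ is the upper envelope of $\spt\|W\|$, so $w$ is homogeneous of degree one. It is Lipschitz, and it solves the Euclidean minimal surface equation where it is positive. After a rotation, $w\ge\lambda x$ on $\{x>0\}$ for some $\lambda>0$. Take the largest such $\lambda$.

On $\{x>0\}$, the function $w-\lambda x$ is a non-negative solution of a uniformly elliptic equation $a^{ij}D_{ij}v=0$. If it did not vanish identically, the strong maximum principle and Hopf's barrier would give $w-\lambda x\ge cx$ on the unit hemisphere. By homogeneity this would contradict the choice of $\lambda$. So $\spt\|W\|$ contains the half-hyperplane $\{t=\lambda x,\ x\ge0\}$.

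Take tangent cones successively at points of $L$, at most $n-1$ times. We arrive at a book $\bC$ that has this half-hyperplane as a page, so it is not flat. By \eqref{eq:Q} and (F3), it has at most $N$ pages. It is a limit of rescalings of $V$ centred on $\partial M$. By Theorem \ref{thm:sheeting}, the rescaled copies of $\Bad$ accumulate at the origin, so $\bC$ is a blow-up. Hence it has exactly $N$ pages, contrary to Proposition \ref{prop:transversal}.

\emph{Step 3: each $u=u_j$ satisfies \eqref{eq:pucci}.} Outside $\Bad_k$, $u$ is $C^{1,1}$ and its graph has mean curvature $O(\kappa)$ almost everywhere. So \eqref{eq:pucci} holds there in the viscosity sense. At $z\in\Bad_k$ we have $u(z)=0$, so a function touching $u$ from above has non-negative Hessian. It remains to treat a quadratic polynomial $\phi$ that touches $u$ from below at $z$. We may assume that it does so strictly.

By Step 2, $D\phi(z)=0$. In orthogonal coordinates $p$ centred at $z$, write $\phi=\frac12\sum_i\lambda_ip_i^2$. If every $\lambda_i\le0$, there is nothing to prove. So suppose that $\lambda_1>0$. For small $\delta>0$, the function $u-\phi-\delta|p_1|$ has a local minimum at a point $p^\delta$ near $z$. Choose the sign so that $\pm p_1^\delta\ge0$. Up to an additive constant, $\phi\pm\delta p_1$ touches $u$ from below at $p^\delta$, and its derivative $\lambda_1p_1^\delta\pm\delta$ in the first direction is nonzero. By Step 2, $p^\delta\notin\Bad_k$. The inequality at $p^\delta$ gives $\mathcal M^-(D^2\phi)\le C\kappa$, as required.

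By Lemma \ref{lem:obstacle}, each $u_j$ is $C^{1,1}$. So near the origin every point of $\Bad_k$ is a contact point, and $V_k$ has no singular points. This contradicts $0\in\Bad_k$.
\end{proof}

\section{Compactness}

\subsection{Proof of Theorem \ref{thm:main}}
Let $V$ satisfy (S1)--(S3). If $\Bad\ne\emptyset$, then by Lemma \ref{lem:density} some blow-up is a book with $N<\infty$ pages. Propositions \ref{prop:transversal} and \ref{prop:parallel} then contradict each other. Hence $V$ is tame. Proposition \ref{prop:tame}, applied to the constant sequence, gives the bounds on $\sing V$. A sequence as in the theorem consists of tame varifolds, so (F2) and Proposition \ref{prop:tame} give the remaining statements. \qed

\subsection{Proof of Corollary \ref{cor:smooth}}
Let $u_j$ be one of the graphs at a contact point. Almost everywhere on $\{u_j=0\}$ we have $Du_j=0$ and $D^2u_j=0$. So the mean curvature of the graph agrees there with $H_{\partial M}$, up to sign, and it vanishes almost everywhere by (S4). Thus $u_j$ solves the minimal surface equation and is smooth. By the strong maximum principle, the graphs through a contact point coincide.

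For a sequence satisfying (S1)--(S4), the graphs near a contact point of the limit are minimal for the same reason, so they converge smoothly. The limit graphs are minimal, and hence $H_{\partial M}=0$ almost everywhere on their zero sets. Since the mass of $V$ on $\partial M$ is carried by contact points, $V$ satisfies (S4). \qed

\appendix
\section{Three lemmas on elliptic equations}

For $|Du|\le1$ and small $\kappa$, the minimal surface equation for a graph over $T$ has the form $a^{ij}(p,u,Du)D_{ij}u=b(p,u,Du)$. Here $a$ is uniformly elliptic and $b$ is $O(\kappa)$ in $C^2$. Let $\mathcal M^\pm$ be the Pucci operators with the same ellipticity constants. A function in $W^{2,p}$, $p>n$, whose graph has mean curvature $O(\kappa)$ satisfies, in the viscosity sense,
\begin{equation}\label{eq:pucci}
\mathcal M^-(D^2u)\le C\kappa,\qquad\mathcal M^+(D^2u)\ge-C\kappa.
\end{equation}

\begin{lemma}\label{lem:obstacle}
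Let $u\ge0$ be $1$-Lipschitz on $T\cap B_1$, with minimal graph over $\{u>0\}$, and suppose that it satisfies \eqref{eq:pucci}. Then $u$ is locally $C^{1,1}$. If $u$ vanishes somewhere in $B_{1/2}$, then $\|u\|_{C^{1,1}(T\cap B_{1/2})}\le C\kappa$.
\end{lemma}

\begin{proof}
Suppose that $u$ has a zero in $B_{1/2}$, and let $\delta=\dist(\cdot,\{u=0\})$. The Harnack inequality \cite[Theorem 4.3]{CC} gives $u\le C\kappa\delta^2$ in $B_{3/4}$. Apply the interior $C^{1,\alpha}$ and Schauder estimates \cite{GT} on balls of radius comparable to $\delta$ in $\{u>0\}$. They give $|Du|\le C\kappa\delta$ and $|D^2u|\le C\kappa$ on $\{u>0\}\cap B_{5/8}$. Hence $Du$ exists everywhere in $B_{1/2}$ and is $C\kappa$-Lipschitz. The first assertion follows by rescaling about each zero.
\end{proof}

\begin{lemma}\label{lem:slit}
Let $w(y,s)\ge0$ be harmonic in $\{s>0\}\subset\R^n$, and locally $C^{0,3/4}$ up to $L=\{s=0\}$. Let $Z$ be a closed subset of $L$ with $\emptyset\ne Z\ne L$. If $w=0$ on $Z$ and $\partial_sw=0$ on $L\setminus Z$, then $w=0$.
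\end{lemma}

\begin{proof}
The even extension of $w$ is harmonic in the connected set $\R^n\setminus Z$. Suppose that it is positive there. Choose a ball of $L\setminus Z$ with a point of $Z$ on its boundary. Take this point as the origin, and let $e_1$ be the inward normal of the ball. Put $E=\{s=0,\ y_1\le0\}$, and consider the cones
\[
U_\theta=\{p\in\R^n:\dist(p,E)>\theta|p|\}.
\]
Each carries a positive homogeneous harmonic function $h_\theta$ that vanishes on its boundary. As $\theta\downarrow0$, the first Dirichlet eigenvalue of $U_\theta\cap\mathbb S^{n-1}$ converges to that of $\mathbb S^{n-1}\setminus E$, whose eigenfunction is $\operatorname{Re}\sqrt{y_1+is}$. So the degree of $h_\theta$ tends to $1/2$. Fix $\theta$ for which it is less than $3/4$.

For small $r$, the set $\overline{U_\theta}\cap\{0<|p|\le r\}$ is disjoint from $Z$. By the maximum principle, $w\ge ch_\theta$ on this set. This contradicts $w(p)\le C|p|^{3/4}$.
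\end{proof}

\begin{lemma}\label{lem:hopf}
Let $w(y,t)$ be $C^1$ on a half-ball $\{t\ge0\}$ about the origin, with $w(0)=0$. Suppose that for $t>0$ it is smooth and positive, and solves $a^{ij}D_{ij}w+b\cdot Dw+ew=0$. If $a$ is uniformly elliptic and $|b|+|e|\le Ct^{-3/4}$, then $\partial_tw(0)>0$.
\end{lemma}

\begin{proof}
Let $\mathcal L=a^{ij}D_{ij}+b\cdot D-|e|$, so that $\mathcal Lw\le0$. Put $\psi=t+t^{9/8}-|y|^2$. Then $\mathcal L\psi\ge ct^{-7/8}-Ct^{-3/4}>0$ for small $t$. Consider a small cylinder $\{|y|<\rho,\ 0<t<\rho^2/2\}$. On its bottom and its side $\psi\le0$, and on its top $w$ is positive. Hence $w\ge c\psi$ in the cylinder, by the maximum principle.
\end{proof}

\end{document}
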